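\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumerate,geometry,hyperref}

\newcommand{\cat}[1]{\mathrm{#1}}
\newcommand{\SepStk}{\cat{SepStk}}
\newcommand{\Mfld}{\cat{Mfld}}
\newcommand{\Eucl}{\cat{Eucl}}
\newcommand{\Shv}{\cat{Shv}}
\newcommand{\PSh}{\cat{PSh}}
\newcommand{\Spc}{\cat{Spc}}
\newcommand{\Sp}{\cat{Sp}}
\newcommand{\Glo}{\cat{Glo}}
\newcommand{\Thom}{\cat{Thom}}
\newcommand{\Corr}{\cat{Corr}}
\newcommand{\Gen}{\cat{Gen}}
\newcommand{\PreSp}{\cat{PreSp}}
\newcommand{\Fl}{\cat{Fl}}
\newcommand{\Emb}{\cat{Emb}}
\newcommand{\htp}{\mathrm{htp}}
\newcommand{\gl}{\mathrm{gl}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\cofib}{cofib}
\newcommand{\iHom}{\underline{\Hom}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
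\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Jj}{\mathcal{J}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\Uu}{\mathcal{U}}
\newcommand{\Vv}{\mathcal{V}}
\newcommand{\Ww}{\mathcal{W}}
\newcommand{\Xx}{\mathcal{X}}
\newcommand{\Yy}{\mathcal{Y}}
\newcommand{\Zz}{\mathcal{Z}}
\newcommand{\Sh}{\Pi_{\infty}}
\newcommand{\quot}{/\!\!/}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\iso}{\xrightarrow{\;\sim\;}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Main Theorem}
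\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Global spectra and the stable homotopy theory of stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We identify global spectra, for all compact Lie groups, with homotopy invariant sheaves of spectra with transfers on separated differentiable stacks, and also with cohomology theories on such stacks that are graded by vector bundles. This answers a question of Clough, Cnossen and Linskens. We also strengthen their unstable theorem, by showing that the maps between the global homotopy types of any two separated stacks are computed by the mapping stack.
\end{abstract}

\tableofcontents

\section{Introduction}
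The equivariant cohomology theories that arise in geometry usually carry more than restriction maps. Equivariant K-theory and stable cohomotopy, for instance, can be twisted by equivariant vector bundles, and they have transfers along bundles of closed manifolds. Such theories are called \emph{genuine}. Schwede's \emph{global spectra} represent genuine theories for all compact Lie groups at once, and one motivation for them is that they should be the genuine cohomology theories on stacks \cite[Preface]{Sch18}.

The unstable form of this expectation is the main theorem of Clough, Cnossen and Linskens \cite{CCL}. Let $\SepStk$ be the site of separated differentiable stacks and open covers. They construct a functor $\Sh^{\Glo}\colon\Shv(\SepStk)\to\PSh(\Glo)$ that identifies global spaces with homotopy invariant sheaves, and they show that
\begin{equation}\label{eq:CCL}
\Sh^{\Glo}(\Yy)(\BB G)\simeq\Sh\iHom(\BB G,\Yy)
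\end{equation}
for every separated stack $\Yy$ and compact Lie group $G$. With coefficients in spectra, their theorem describes only the naive cohomology theories. They ask for an extension to genuine theories and global spectra, and note that genuine theories on stacks had not been defined.

We give two definitions and prove that both yield global spectra. The first uses twists. An object of the $\infty$-category $\Gen$ assigns a space $E(\Xx;V)$ to each separated stack $\Xx$ with a vector bundle $V$, subject to descent, homotopy invariance and a suspension isomorphism for vector bundles. The second uses transfers. We construct an $\infty$-category $\Corr$ of separated stacks whose morphisms are, up to homotopy, spans
\[
\Xx\xleftarrow{\;p\;}\Mm\xrightarrow{\;g\;}\Yy
\]
in which $p$ is a representable submersion carrying a fiberwise vector field whose zero locus is proper over $\Xx$. A \emph{homotopy invariant sheaf with transfers} is a presheaf on $\Corr$ whose restriction to $\SepStk$ is a homotopy invariant sheaf. No further axiom is imposed.

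The closest earlier results are the following.
\begin{itemize}
\item Global spectra give rise to cohomology theories on orbifolds and stacks \cite{Sch20,Jur20}. They form a partially lax limit of the categories of $G$-spectra \cite{LNP}, and Brink and Lenz \cite{BL26} characterize them by a universal property in which representation spheres are inverted. Genuine coefficient categories over a fixed stack or global space are studied in \cite{Cno23,KP26}. Our first description is a geometric counterpart of \cite{LNP,BL26}, but its proof does not use their descriptions.
\item For \emph{finite} groups, $G$-spectra and global spectra are spectral Mackey functors, by Guillou--May \cite{GM24} and Lenz \cite{Len22}. Connective spectra are grouplike homotopy invariant sheaves on manifolds with transfers along finite covers; see the introduction of \cite{EHKSY}, whose motivic recognition principle is the model for ours. We know of no earlier description by correspondences that covers groups of positive dimension.
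\item Dold \cite{Dol74} described stable cohomotopy groups by fiberwise fixed point problems, and Ulrich \cite{Ulr88} did so equivariantly. Related Pontryagin--Thom theorems hold for derived orbifolds \cite{Par23} and, coherently, for derived manifolds \cite{BK26}. The use of zero loci in place of transversality comes from this circle of ideas.
\item Berwick-Evans, Boavida de Brito and Pavlov \cite{BBP} proved the analogue of \eqref{eq:CCL} for maps out of an arbitrary manifold. Sati and Schreiber \cite{SS21} call this the \emph{smooth Oka principle} and extend it to certain orbifold singularities and truncated coefficients.
\end{itemize}

\begin{theorem*}[\ref{cor:oka}, \ref{thm:gen}, \ref{thm:transfers}]
\leavevmode
\begin{enumerate}[(1)]
\item For every separated stack $\Xx$ and every sheaf $F$ on $\SepStk$ there is a natural equivalence
\[
\Hom_{\PSh(\Glo)}(\Sh^{\Glo}\Xx,\Sh^{\Glo}F)\simeq\abs{F(\Xx\times\Delta^\bullet)}.
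\]
If $F$ is a separated stack $\Yy$, the right-hand side is $\Sh\iHom(\Xx,\Yy)$.
\item There are equivalences of $\infty$-categories
\[
\Gen\;\simeq\;\Sp^{\gl}\;\simeq\;\Shv^{\htp}(\Corr;\Sp).
\]
On a quotient stack $M\quot G$, the theory associated with a global spectrum is the equivariant cohomology of $M$ represented by the underlying $G$-spectrum.
\item Homotopy invariant sheaves of \emph{spaces} with transfers are equivalent to connective global spectra: $\Shv^{\htp}(\Corr)\simeq\Sp^{\gl}_{\geq0}$.
\end{enumerate}
\end{theorem*}

Part (1) extends \eqref{eq:CCL} from $\BB G$ to all separated stacks, and it is an input to the statements about transfers. Let us indicate why vector fields appear. In positive dimension, the restriction of an orbit to a subgroup need not be a finite union of orbits, and the double coset formula involves Euler characteristics. Deformations of vector fields turn such relations into homotopies. Vector fields also provide additive inverses, through $-x\partial_x$ on $\R$, so that (3) needs no grouplike condition. Along the way we show that the space of correspondences from $M\quot G$ to $\Yy$, for $M$ closed, is the space of maps between the global suspension spectra (Theorem~\ref{thm:PT}). We make no such claim for general sources, and we do not compare monoidal structures. Separatedness cannot be dropped, even from the theorem of \cite{CCL} (Remark~\ref{rmk:nonsep}).

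As in the unstable case, one may prescribe the isotropy groups.

\begin{corollary*}[\ref{cor:families}]
For a global family $\Ff$, parts (2) and (3) hold for stacks with isotropy groups in $\Ff$ and $\Ff$-global spectra.
\end{corollary*}

\subsection*{Structure of the article}
Section~\ref{sec:oka} fixes conventions and proves part (1). Section~\ref{sec:gen} defines $\Gen$ and compares it with orthogonal spectra. In Section~\ref{sec:transfers} we construct $\Corr$, compute its mapping spaces, and deduce the remaining statements.

\section{The Oka principle for stacks}\label{sec:oka}
In this section we show that the homotopy localization of a sheaf on $\SepStk$ requires no sheafification.

\subsection{Stacks and shapes}
Manifolds are Hausdorff and second countable, and their components may have different dimensions. Groups are compact Lie groups, and representations are orthogonal and finite-dimensional. Unless stated otherwise, a \emph{stack} is a separated differentiable stack, that is, a stack on $\Mfld$ with a smooth atlas and proper diagonal. A presheaf $F$ is \emph{homotopy invariant} if it inverts the projections $\Xx\times\R\to\Xx$. We write $\Delta^n$ for the affine hyperplane $\sum x_i=1$ in $\R^{n+1}$. We use the following results of \cite{CCL}.
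\begin{enumerate}[(a)]
\item Every stack has an open cover by stacks $V\quot G$, with $V$ a representation. A map of sheaves which is an equivalence on these is an equivalence. Hence equivalences of homotopy invariant sheaves are detected on the stacks $\BB G$ \cite[2.7, 2.9, 2.19]{CCL}.
\item The reflection onto homotopy invariant presheaves is $L_\R F(\Xx)=\abs{F(\Xx\times\Delta^\bullet)}$ \cite[2.15]{CCL}.
\item The reflection $L_{\htp}$ onto homotopy invariant sheaves is identified with $\Sh^{\Glo}$ by an equivalence $\Shv^{\htp}(\SepStk)\simeq\PSh(\Glo)$ \cite[2.32]{CCL}.
\end{enumerate}
The coarse space $\abs\Xx$ is locally compact, Hausdorff and second countable, and its open subsets are the open substacks. By (a) and averaging, smooth partitions of unity exist, affine bundles over $\Xx$ have sections, and a section over a closed embedded substack extends to $\Xx$.

Let $\Eucl$ be the category of manifolds diffeomorphic to some $\R^n$. The proof of (b) applies to any small $\infty$-category $\Cc$ with an action of $(\Eucl,\times)$. The localization $\Cc_\R$ of $\Cc$ at the projections therefore has mapping spaces $\abs{\Hom(X\times\Delta^\bullet,Y)}$.

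The \emph{shape} of a presheaf $A$ on $\Mfld$ is $\Sh A=\abs{A(\Delta^\bullet)}\simeq\colim_{\Eucl^{\op}}A$. This functor preserves colimits and finite products, and it inverts local equivalences and smooth homotopy equivalences. Similarly, a presheaf $A$ on $G$-manifolds has a $G$-space $\Sh^GA$ with fixed points $(\Sh^GA)^K=\abs{A(G/K\times\Delta^\bullet)}$. By \cite[Theorem~4.4.16]{Cno23}, this identifies homotopy invariant sheaves on $G$-manifolds with $G$-spaces, so that for such a sheaf
\begin{equation}\label{eq:Gspace}
A(M)\simeq\Hom_G(M,\Sh^GA).
\end{equation}
We fix a smooth function $\epsilon\colon\R\to[0,1]$ that is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Linear homotopies are parametrized by $\epsilon(u)$, $u\in\R$.

\begin{lemma}\label{lem:fiberwise}
Let $P\to Q$ be a map of presheaves on $\Mfld$. For $c\colon N\to Q$ with $N\in\Eucl$, put $P_c=P\times_QN$.
\begin{enumerate}[(1)]
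\item Suppose that for each $c$, the map $P_c|_O\to O$ is a shape equivalence for all open $O\subseteq N$ subordinate to some cover. Then $P\to Q$ is a shape equivalence.
\item Suppose that $P_{c(x)}\to P_c$ is a shape equivalence for all $c$ and all $x\in N$. Then $\Sh$ preserves all pullbacks of $P\to Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
On $\Eucl$ we have $Q=\colim_cN$ and $P=\colim_cP_c$. In (1), the sets $O$ generate a covering sieve, so $\Sh P_c\simeq\colim_O\Sh O\simeq\Sh N$. In (2), two-out-of-three shows that $c\mapsto\Sh P_c$ inverts all morphisms. It is thus a local system on $\Sh Q$ with total space $\Sh P$, so $\Sh P_c$ is the fiber of $\Sh P\to\Sh Q$ over $c$. The same applies to every base change of $P\to Q$, which proves the claim.
\end{proof}

We call $P\to Q$ \emph{fiberwise contractible} if each $P_c\to N$ has a section and a homotopy over $N$ from the identity to that section. Such a map satisfies (1).

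\subsection{Paths and descent}
For $a<b$, let $I_{a,b}$ be the sheaf obtained from $\R$ by collapsing $(-\infty,a)$ and $(b,\infty)$ to two points $-$ and $+$. It is a pushout along a monomorphism, hence a sheaf of sets. Put $I=I_{0,1}$. The function $\beta=3\epsilon-1$ defines a map $I\to\R$, and the composite $I\to\R\to I$ is linearly homotopic to the identity relative to $\pm$. In particular $I$ is contractible.

\begin{lemma}\label{lem:paths}
For a sheaf $B$ on $\Mfld$, the functor $\Sh$ preserves all pullbacks of $B^I\to B\times B$.
\end{lemma}
\begin{proof}
We check Lemma~\ref{lem:fiberwise}(2) for $(c_-,c_+)\colon N\to B\times B$, where $N$ is a vector space and the chosen point is $0$. Let $P_N$ be the sheaf of pairs $(x,\gamma)$, with $x\in N$ and $\gamma\colon I\to B$ a path from $c_-(x)$ to $c_+(x)$. Let $P_0\subseteq P_N$ be the subsheaf where $x=0$. Define $P'_0\subseteq P'_N$ in the same way using $I_{-2,3}$. The quotient map $I_{-2,3}\to I$ is linearly homotopic, relative to $\pm$, to an affine isomorphism. So the induced maps $P_N\to P'_N$ and $P_0\to P'_0$ are homotopy equivalences.

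Choose a smooth $\chi\colon\R\to[0,1]$ that is $0$ on $[-1,2]$ and $1$ outside $(-2,3)$. Define $H_u\colon P_N\to P'_N$ by $H_u(x,\gamma)=((1-u)x,\gamma')$, where $\gamma'$ is glued from
\[
c_-\bigl((1-u\chi(t))x\bigr)\ \ (t<0),\qquad\gamma(t)\ \ (-1<t<2),\qquad c_+\bigl((1-u\chi(t))x\bigr)\ \ (t>1).
\]
Then $H_0$ is the map above, $H_1$ lands in $P'_0$, and every $H_u$ sends $P_0$ to $P'_0$. By two-out-of-six, $P_0\to P_N$ is a shape equivalence.
\end{proof}

\begin{theorem}\label{thm:oka}
Let $\Ss$ be a stack and $F$ a sheaf of spaces on $\SepStk_{/\Ss}$. Then $L_\R F$ is a sheaf.
\end{theorem}
\begin{proof}
For a sheaf $D$ on $\SepStk_{/\Ss}$, let $F^D$ be the sheaf $N\mapsto\Hom(D\times N,F)$ on $\Mfld$. Then $L_\R F(\Xx)=\Sh F^{\Xx}$.

\emph{Covers by two open sets.} Let $\Xx=\Uu\cup\Vv$, and put $\Ww=\Uu\cap\Vv$ and $B=F^{\Ww}$. Consider the subsheaf
\[
D=(\Uu\times\{-\})\cup(\Ww\times I)\cup(\Vv\times\{+\})\subseteq\Xx\times I.
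\]
We have $F^D=F^\Uu\times_BB^I\times_BF^\Vv$. As $B\to B^I$ is a homotopy equivalence, Lemma~\ref{lem:paths} gives $\Sh F^D\simeq\Sh F^\Uu\times_{\Sh B}\Sh F^\Vv$. It remains to show that $D\to\Xx$ is a homotopy equivalence over $\Xx$.

Choose a smooth $\tau\colon\Xx\to[-1,2]$ equal to $-1$ outside $\Vv$ and to $2$ outside $\Uu$. Its graph is a section of $D$. Move the coordinate $t\in I$ linearly to $\beta(t)$, and then linearly from $\beta(t)$ to $\tau(x)$. The first homotopy clearly preserves $D$. During the second, a point of $\Uu\times\{-\}$ outside $\Vv$ keeps the coordinate $-1$, so a neighborhood of it stays in $\Uu\times\{-\}$. The same holds for $\Vv\times\{+\}$. Thus the second homotopy also preserves $D$.

\emph{Countable disjoint unions.} We must show that $\Sh$ preserves a countable product $\prod_iA_i$ of sheaves on $\Mfld$. By \cite[Theorem~1.1]{BBP}, for every sheaf $A$ on $\Mfld$ and manifold $M$ we have $L_\R A(M)\simeq\Hom(\Sh M,\Sh A)$. For $A=\coprod_iA_i$ and $M$ the discrete index set, this reads
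\[
\Bigl|\prod_j\coprod_iA_i(\Delta^\bullet)\Bigr|\iso\prod_j\coprod_i\abs{A_i(\Delta^\bullet)}.
\]
Both sides are coproducts indexed by the functions $j\mapsto i(j)$. The summand of the identity function gives the claim.

\emph{General covers.} Let $R$ be a covering sieve of open subsets of $\Xx$, and put $F'(\Uu)=\lim_{\Ww\in R}L_\R F(\Ww\cap\Uu)$. Like $L_\R F$, the presheaf $F'$ satisfies descent for the two kinds of covers above. Call an open set $\Uu$ \emph{good} if $L_\R F\to F'$ is an equivalence on all open subsets of $\Uu$. The members of $R$ are good, and good sets are closed under finite unions and countable disjoint unions. Hence relatively compact open sets are good. An exhaustion of $\abs\Xx$ by compact sets writes $\Xx$ as the union of two open sets, each a countable disjoint union of relatively compact ones. So $\Xx$ is good.
\end{proof}

\begin{corollary}\label{cor:oka}
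For a sheaf $F$ on $\SepStk$ and a stack $\Xx$, we have $\Hom(\Sh^{\Glo}\Xx,\Sh^{\Glo}F)\simeq\abs{F(\Xx\times\Delta^\bullet)}$. In particular, $\Sh^{\Glo}$ induces a fully faithful functor $\SepStk_\R\to\PSh(\Glo)$.
\end{corollary}
\begin{proof}
The left-hand side is $L_{\htp}F(\Xx)$ by (c), and $L_\R F\simeq L_{\htp}F$ by Theorem~\ref{thm:oka}.
\end{proof}

\begin{remark}\label{rmk:nonsep}
On the site of \emph{all} differentiable stacks, equivalences of homotopy invariant sheaves are not detected on classifying stacks, even if all Lie groups are allowed. Indeed, suppose that $\Tt$ is nonempty and that every open substack of $\Tt\times N$ has the form $\Tt\times O$. Then $F\mapsto\Sh F^\Tt$ preserves colimits of presheaves and inverts covering sieves and projections, so it computes $L_{\htp}F(\Tt)$. This applies to $\BB G$ for any Lie group $G$, and to the quotient $\Tt$ of the torus $T^2$ by an irrational linear flow.

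The map $T^2\to\Tt$ is a principal $\R$-bundle of sheaves of sets. It is therefore a shape equivalence, and it remains so after applying $\iHom(\BB G,-)$, which changes neither side. On the other hand, $\iHom(\Tt,T^2)=T^2$ is connected. The shape of $\iHom(\Tt,\Tt)$ is not connected, because $\Sh\Tt\simeq\Sh T^2$ is not contractible.
\end{remark}

\section{Genuine cohomology theories}\label{sec:gen}
In this section we define genuine cohomology theories on stacks and identify them with global spectra.

\subsection{Twisting by vector bundles}
The following is a version for stacks of the indexing category of orthogonal spectra \cite{MM02}. One should think of $(\Xx,V)$ as the Thom spectrum of $-V$.

\begin{definition}[Thom category]
The objects of the $(2,1)$-category $\Thom$ are the pairs $(\Xx,V)$ of a stack and a vector bundle with a metric. A morphism $(\Xx',W)\to(\Xx,V)$ consists of a closed subset $C\subseteq\abs{\Xx'}$, its \emph{support}, and the germ along $C$ of a triple $(f,\phi,s)$. Here $f$ is a map to $\Xx$, $\phi\colon f^*V\to W$ is a linear isometric embedding, and $s$ is a section of the orthogonal complement of $\phi$ with zero locus $C$. Germs are formed by taking the filtered colimit of the groupoids of such triples. Composition is given by
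\[
(C',f',\phi',s')\circ(C,f,\phi,s)=\bigl(C\cap f^{-1}C',\ f'f,\ \phi\circ f^*\phi',\ s+\phi(f^*s')\bigr).
\]
The empty stack is a zero object, and the zero morphisms are those with empty support.
\end{definition}

We suppress pullbacks of bundles from the notation. For a bundle $U$ on $\Xx$, the projection and the tautological section define a morphism $\theta_U\colon(U,V\oplus U)\to(\Xx,V)$ supported on the zero section.

\begin{definition}[Genuine cohomology theory]\label{def:gen}
A presheaf of spaces $E$ on $\Thom$ is a \emph{prespectrum} if, for every $(\Xx,V)$, the presheaf $\Xx'\mapsto E(\Xx';V)$ on $\SepStk_{/\Xx}$ is a homotopy invariant sheaf. It is a \emph{genuine cohomology theory} if in addition
\[
E(\Xx;V)\xrightarrow{\theta_U^*}E(U;V\oplus U)\longrightarrow E(U\setminus0;V\oplus U)
\]
is a fiber sequence for all $\Xx$, $V$ and $U$. We write $\Gen\subseteq\PreSp$ for the resulting $\infty$-categories.
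\end{definition}

A prespectrum is \emph{reduced}, meaning that $E(\emptyset)\simeq*$, so its values are pointed. The composite above is canonically null, as it is induced by a zero morphism. We write $\PSh_*$ for reduced presheaves.

Let $y(\Xx,V)$ denote the representable presheaf, and let $W$ be a $K$-representation. Let $\xi$ be the sheaf on $\Mfld$ whose $N$-points are the triples $(f,\phi,s)$ defined on all of $\BB K\times N$. Let $\xi^\circ\subseteq\xi$ be the subsheaf where $s$ has no zeros. Passing to germs gives a map
\begin{equation}\label{eq:local}
\xi/\xi^\circ\longrightarrow y(\Xx,V)(\BB K\times-;W).
\end{equation}
On both sides, a stalk consists of the base point and the germs of triples with $s=0$ at the given point. So \eqref{eq:local} is a shape equivalence. Note that $\xi$ lies over $\Xx^K:=\iHom(\BB K,\Xx)$.

Let $\Thom_0\subseteq\Thom$ be the full subcategory on the zero object and the pairs $(\BB G\times\R^n,V)$, with $V$ a $G$-representation.

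\begin{proposition}\label{prop:presp}
Restriction is an equivalence $\PreSp\simeq\PSh_*((\Thom_0)_\R)$, with inverse given by right Kan extension.
\end{proposition}
\begin{proof}
Every bundle with metric on a stack $U\quot G$, with $U$ a representation, is pulled back from $\BB G$. So restriction is conservative, by (a) and homotopy invariance. As right Kan extension is a fully faithful right adjoint, it suffices to show that it sends a reduced homotopy invariant presheaf $F$ on $\Thom_0$ to a prespectrum.

The value of the extension at $(\Xx,V)$ is $\Hom(L_\R y(\Xx,V)|_{\Thom_0},F)$, which is homotopy invariant in $\Xx$. By \eqref{eq:local}, it remains to see that $\Sh\xi/\Sh\xi^\circ$ turns open covers of $\Xx$ into colimit diagrams. If the $\Uu_i$ cover $\Xx$, then the subsheaves $\Uu_i^K$ cover $\Xx^K$, because a map $\BB K\times N\to\Xx$ induces a continuous map $N\to\abs\Xx$. The sheaves $\xi$ and $\xi^\circ$ for $\Uu_i$ are the pullbacks to $\Uu_i^K$. The claim follows from the universality of colimits.
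\end{proof}

Every reduced presheaf $F$ on $\Thom$ thus has a reflection $F\to\widehat F$ into $\PreSp$, and $\widehat F(\BB G;V)\simeq L_\R F(\BB G;V)$. Colimits of prespectra are computed pointwise on the objects $(\BB G,V)$.

\subsection{Underlying equivariant spectra}
\begin{construction}\label{cons:underlying}
For a reduced presheaf $F$ on $\Thom$ and a $G$-representation $V$, define the pointed $G$-space
\[
F_G(V)=\Sh^G\bigl(M\mapsto F(M\quot G;V)\bigr).
\]
Let $T^U(M)$ be the set of closed invariant subsets $C\subseteq M$ together with a germ of an equivariant map to $U$ with zero locus $C$. By \eqref{eq:local}, we have $\Sh^GT^U\simeq U/(U\setminus0)\simeq S^U$. An element of $T^U(M)$ defines a morphism $(M\quot G,V\oplus U)\to(M\quot G,V)$, so we obtain structure maps
\[
S^U\wedge F_G(V)\to F_G(V\oplus U).
\]
Choose a sequence $V_0\subseteq V_1\subseteq\cdots$ exhausting a complete $G$-universe. The \emph{underlying $G$-spectrum} of $F$ is $u_GF=\colim_nS^{-V_n}\otimes\Sigma^\infty F_G(V_n)$. A map is a \emph{stable equivalence} if it is inverted by every $u_G$.
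\end{construction}

The map $F\to\widehat F$ induces equivalences $F_G(V)\simeq\widehat F_G(V)$, and $u_G$ preserves colimits of prespectra. For $K\leq G$, the restriction of $u_GF$ to $K$ is $u_KF$. Geometric fixed points detect equivalences of $G$-spectra \cite[Proposition~3.3.10]{Sch18}. Hence stable equivalences are detected by the functors
\begin{equation}\label{eq:Phi}
\Phi^KF=\colim_W\Sigma^{-\dim W^K}\Sigma^\infty L_\R F(\BB K;W),
\end{equation}
where $W$ runs through an exhaustive sequence of $K$-representations.

\begin{proposition}\label{prop:stable}
A prespectrum $E$ is genuine if and only if all adjoint structure maps $E_G(V)\to\Omega^UE_G(V\oplus U)$ are equivalences. The reflection $\PreSp\to\Gen$ is the localization at the stable equivalences.
\end{proposition}
\begin{proof}
The three terms in Definition~\ref{def:gen} are homotopy invariant sheaves over $\Xx$. As in Proposition~\ref{prop:presp}, the condition need only be checked for $\Xx=\BB G$. By \eqref{eq:Gspace}, it then says that the adjoint structure map is an equivalence on $G$-fixed points. This proves the first claim. It follows that $E_G(V)\simeq\Omega^\infty(S^V\otimes u_GE)$ for genuine $E$. So a stable equivalence between genuine theories is an equivalence.

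Genuine theories are the prespectra that are local for the maps
\[
\lambda\colon\cofib\bigl(y(U\setminus0,V\oplus U)\to y(U,V\oplus U)\bigr)\longrightarrow y(\Xx,V).
\]
As the functors $u_G$ preserve colimits, it remains to show that $\Phi^K\lambda$ is an equivalence for all $K$; compare \cite[Lemma~III.4.5]{MM02}.

Evaluate $\lambda$ at $(\BB K\times-;W)$. By \eqref{eq:local}, its source is locally the quotient of the sheaf of tuples $(f,\phi,\psi,u,s')$ by the subsheaf where $(u,s')\neq0$. Here $(\phi,\psi)$ embeds $f^*V\oplus f^*U$ in $W$, $u$ is a section of $f^*U$, and $s'$ is a section of the complement. The map $\lambda$ sends this tuple to $(f,\phi,s'+\psi u)$.

These sheaves, the map $\lambda$ and the transition maps in \eqref{eq:Phi} all lie over $\Xx^K$. Writing $\Xx^K$ as a colimit of Euclidean spaces $N$, we may pull back to one such $N$. Then $f^*V$ and $f^*U$ are constant, with fibers $K$-representations $V'$ and $U'$. Let $\mathbf L$ denote spaces of linear isometric embeddings. On shapes, $\lambda$ becomes the map of Thom spaces over
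\[
\mathbf L(V'\oplus U',W)^K\longrightarrow\mathbf L(V',W)^K
\]
for a bundle of rank $\dim W^K-\dim(V')^K$ and its pullback. Both bases are products of Stiefel manifolds whose connectivity tends to infinity with $W$. Hence we obtain an equivalence in the colimit \eqref{eq:Phi}.
\end{proof}

\subsection{Global spectra}
The $\infty$-category $\Sp^{\gl}$ is the localization of orthogonal spectra at the maps that induce equivalences of underlying $G$-spectra for all $G$ \cite[Chapter~4]{Sch18}. Let $\mathbf O(V,W)$ be the one-point compactification of the space $\xi(V,W)$ of pairs $(\phi,w)$, with $\phi\in\mathbf L(V,W)$ and $w\perp\phi(V)$. The orthogonal spectrum $F_{G,V}=\mathbf O(V,-)/G$ corepresents $X\mapsto X(V)^G$.

A \emph{level equivalence} is a map that induces weak equivalences on $X(V)^G$ for all $G$ and all faithful $V$. Level equivalences are global equivalences. They belong to a topological model structure in which all objects are fibrant and the $F_{G,V}$ with $V$ faithful are cofibrant \cite[Proposition~4.3.5]{Sch18}. Let $\Jj$ be the full topological subcategory on these $F_{G,V}$ and the zero object. The functors $X\mapsto X(V)^G$ preserve pointed homotopy colimits and jointly detect level equivalences. By Elmendorf's argument, the localization at the level equivalences is therefore $\PSh_*(\Jj)$.

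\begin{lemma}\label{lem:J}
The assignment $F_{G,V}\mapsto(\BB G,V)$ extends to a fully faithful functor $\Jj\to(\Thom_0)_\R$.
\end{lemma}
\begin{proof}
Let $V$ be a faithful $G$-representation and $W$ a $K$-representation. Then $G$ acts freely on $\xi(V,W)$. So for $\Xx=\BB G$, the sheaf $\xi$ of \eqref{eq:local} is the manifold $(\xi(V,W)/G)^K$, a vector bundle over a closed manifold. Its one-point compactification is
\[
\xi^+=(\mathbf O(V,W)/G)^K=\Jj(F_{K,W},F_{G,V}).
\]
Let $S^{\mathrm{top}}$ be the sheaf of continuous maps to $\xi^+$, and $S$ the subsheaf of those that are smooth on the preimage of $\xi$. Taking the germ along the preimage of the zero section gives the second map in
\[
S^{\mathrm{top}}\longleftarrow S\longrightarrow y(\BB G,V)(\BB K\times-;W).
\]
Composition is given in all three cases by $[\phi',w']\circ[\phi,w]=[\phi\phi',w+\phi w']$. Evaluating on $\Delta^\bullet$ thus gives a zigzag of simplicial categories.

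Each of $S$ and $S^{\mathrm{top}}$ is the union of two subsheaves: the maps that avoid $\infty$, and the maps that avoid the zero section. The latter is contracted to $\infty$ by scaling. Smooth and continuous maps into a manifold have the same shape, so both sheaves have shape $\Sh\xi/\Sh\xi^\circ$. By \eqref{eq:local}, both maps in the zigzag are shape equivalences.
\end{proof}

\begin{theorem}\label{thm:gen}
There is an equivalence $\Gen\simeq\Sp^{\gl}$. If $E$ corresponds to a global spectrum with underlying $G$-spectrum $X_G$, then $u_GE\simeq X_G$. For a $G$-manifold $M$ and a representation $V$, we have
\[
E(M\quot G;V)\simeq\Hom_{\Sp_G}(\Sigma^\infty_+M,S^V\otimes X_G).
\]
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:presp} and Lemma~\ref{lem:J}, we have a restriction functor $\rho\colon\PreSp\to\PSh_*(\Jj)$ with a fully faithful right adjoint. For faithful $V$, the $G$-space $E_G(V)$ and its structure maps are defined by morphisms of $\Jj$: those induced by maps of $G$-orbits, and the morphisms $[\mathrm{incl},u]$ for $u\in S^{U^K}$. These are given by the same formulas throughout the zigzag of Lemma~\ref{lem:J}. So if $\rho E$ is represented by an orthogonal spectrum $X$, then $E_G(V)\simeq X(V)$ for faithful $V$, compatibly with the structure maps. As faithful representations are cofinal, $u_GE\simeq X_G$.

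Thus a map is a stable equivalence if and only if $\rho$ sends it to a global equivalence. In particular, the unit of the adjunction is a stable equivalence. Hence $\rho$ and its right adjoint induce inverse equivalences between the two localizations. These are $\Gen$, by Proposition~\ref{prop:stable}, and $\Sp^{\gl}$. The last formula follows from \eqref{eq:Gspace}.
\end{proof}

In particular, $\Gen$ is stable, and we write $\map$ for its mapping spectra. Let $\Sigma^\infty_+\Yy\in\Gen$ be the reflection of $y(\Yy,0)$, so that $\Hom(\Sigma^\infty_+\Yy,E)\simeq E(\Yy;0)$. Put $Y=\Sh^G(M\mapsto\Hom(M\quot G,\Yy))$. Applying \eqref{eq:local} on fixed points, we find
\begin{equation}\label{eq:susp}
y(\Yy,0)_G(V)\simeq S^V\wedge Y_+,
\end{equation}
with the evident structure maps. So $u_G\Sigma^\infty_+\Yy\simeq\Sigma^\infty_+Y$. Hence $\Sigma^\infty_+\Yy$ is \emph{connective}, meaning that its equivariant homotopy groups vanish in negative degrees for all groups. Moreover, $\map(\Sigma^\infty_+\BB G,E)\simeq(u_GE)^G$, so the objects $\Sigma^\infty_+\BB G$ are compact generators of $\Gen$.

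\section{Transfers}\label{sec:transfers}
We now replace twists by transfers. The main step is a geometric description of the maps between suspension spectra.

\subsection{Correspondences}
For a representable submersion $p\colon\Mm\to\Xx$, let $T_p$ be the vertical tangent bundle. Composing spans with vector fields requires lifting a vector field along a submersion, which involves a convex set of choices. To obtain a strictly defined composition, we retain all of these choices.

\begin{definition}[Correspondence]
A \emph{convex vector field} $P$ for $p$ assigns to each point $m$ of $\Mm$, compatibly with isomorphisms of points, a convex subset $P_m\subseteq(T_p)_m$ that either equals $\{0\}$ or does not contain $0$. We require that it have a \emph{selection}, that is, a smooth section $s$ of $T_p$ with $s(m)\in P_m$ for all $m$. No other continuity condition is imposed.

A \emph{correspondence} from $(\Xx,V)\in\Thom$ to a stack $\Yy$ consists of a representable submersion $p\colon\Mm\to\Xx$, a map $g\colon\Mm\to\Yy$, a convex vector field $P$ for $p$, and a section $v$ of $p^*V$. We require that the \emph{zero locus}
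\[
Z=\{m\in\abs\Mm: P_m=\{0\},\ v(m)=0\}
\]
be proper over $\abs\Xx$. An isomorphism of correspondences is a germ along $Z$ of an isomorphism over $\Xx\times\Yy$ that preserves $P$ and $v$. For $V=0$ we speak of correspondences from $\Xx$ to $\Yy$.
\end{definition}

An ordinary vertical vector field is a convex one, which we call \emph{single-valued}. A map $\Xx\to\Yy$ is a correspondence with $p$ the identity. A proper representable submersion $\Mm\to\Xx$ with the zero vector field is a correspondence from $\Xx$ to $\Mm$, the counterpart of the Becker--Gottlieb transfer \cite{BG75}.

We wish to identify a correspondence with its thickenings by a vector field that is radial in the normal directions.

\begin{definition}[Flag]
A \emph{flag} of length $n$ is a sequence of correspondences $(\Mm_k,P_k,v_k)$, $0\leq k\leq n$, with germs of embeddings $\Mm_0\to\cdots\to\Mm_n$ over $\Xx\times\Yy$ that identify the zero loci and preserve the sections $v_k$. We require the existence of an \emph{adapted selection}. This is a germ of a vertical vector field $s$ on $\Mm_n$ such that:
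\begin{enumerate}[(1)]
\item $s$ is tangent to each $\Mm_k$ and restricts there to a selection of $P_k$;
\item at each point of $Z$, the linearization $Ds$ induces the identity on the vertical normal space $T_{p_n}/T_{p_0}$.
\end{enumerate}
Deleting and repeating terms makes the groupoids of flags into a simplicial groupoid $\Fl_\bullet((\Xx,V),\Yy)$.
\end{definition}

The adapted selections of a flag form a convex set. We will also use the following observation. Suppose that a vertical vector field $s$ is tangent to $\Mm\subseteq\Mm'$, and that at a zero $z\in\Mm$ its linearization is the identity on the normal space. Then $s$ has no zeros outside $\Mm$ near $z$. Indeed, in coordinates $(x,y)$ with $\Mm=\{y=0\}$, the normal component of $s$ is $B(x,y)y$ for a matrix $B$ that is the identity at $z$.

Let $(\Mm,p,P,v)$ be a correspondence from $(\Xx,V)$ to $\Yy$, and $(\Nn,q,Q)$ one from $\Yy$ to $\Zz$. The vertical tangent bundle $T$ of $\Mm\times_\Yy\Nn\to\Xx$ is an extension
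\begin{equation}\label{eq:ext}
0\to T_q\to T\xrightarrow{\;\pi\;}T_p\to0.
\end{equation}
We define the composite to be $\Mm\times_\Yy\Nn$ with the pullback of $v$ and with
\[
(P*Q)_{(m,m')}=\begin{cases}\pi^{-1}(P_m)&\text{if }0\notin P_m,\\ Q_{m'}&\text{if }P_m=\{0\}.\end{cases}
\]
Its zero locus is the fiber product of the two zero loci, so it is proper over $\Xx$. The operation $*$ is unital. It is also associative: with either bracketing, an iterated product is the preimage of the first factor that is not $\{0\}$ at the given point, if there is one, and is $\{0\}$ otherwise.

\begin{lemma}\label{lem:compose}
The termwise composite of two flags of length $n$ has an adapted selection. In particular, $P*Q$ has a selection.
\end{lemma}
\begin{proof}
Let $s$ and $t$ be adapted selections for $(\Mm_k)$ and $(\Nn_k)$. After shrinking, we may assume that all embeddings are closed. Splittings of \eqref{eq:ext} are the sections of an affine bundle. Choose one over $\Mm_n\times_\Yy\Nn_0$ and extend it successively over the $\Mm_n\times_\Yy\Nn_k$. This gives a splitting $\sigma$ over $\Mm_n\times_\Yy\Nn_n$ that is tangent to each of these substacks. Then $\sigma(s)+t$ is tangent to each $\Mm_k\times_\Yy\Nn_k$ and is a selection of $P_k*Q_k$.

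To check (2), pass to an atlas. Choose fiber coordinates $x$ on $\Mm_n$, and fiber coordinates $y$ on the pullback of $\Nn_n$ in which $\Nn_0$ is a linear subspace $L$. Our vector field is $(s(x),\Gamma(x,y)s(x)+t(x,y))$, where $\Gamma$ and $t$ take values in $L$ whenever $y\in L$. At a point of the zero locus, its derivative is
\[
(\dot x,\dot y)\longmapsto\bigl(Ds\,\dot x,\ \Gamma\,Ds\,\dot x+\partial_xt\,\dot x+Dt\,\dot y\bigr).
\]
The first two summands of the second entry lie in $L$. By (2) for $s$ and $t$, this map is the identity modulo $T_{p_0}\times L$.
\end{proof}

\begin{construction}\label{cons:corr}
For each $n$, stacks and flags of length $n$ form a $(2,1)$-category, and these categories are simplicial in $n$. Geometric realization preserves finite products, so we obtain an $\infty$-category $\Corr$ whose objects are stacks and whose mapping spaces are
\[
\Corr(\Xx,\Yy)=\abs{\Fl_\bullet(\Xx,\Yy)}.
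\]
It has an action of $\Eucl$ and receives a functor from $\SepStk$.

A morphism $(C,f,\phi,s)\colon(\Xx',W)\to(\Xx,V)$ in $\Thom$ acts on flags by pulling back along $f$ and replacing $v$ by $s+\phi(v)$. The new zero locus is the part of the pulled back zero locus that lies over $C$, so it is proper over $\Xx'$. This action only pulls back the convex vector fields, so it commutes with composition. We obtain a functor
\[
\Corr\to\PSh_*(\Thom),\qquad\Yy\mapsto\Kk_\Yy,\qquad\Kk_\Yy(\Xx;V)=\abs{\Fl_\bullet((\Xx,V),\Yy)}.
\]
The identity correspondences define a map $\iota\colon y(\Yy,0)\to\Kk_\Yy$, natural in $\Yy\in\SepStk$.
\end{construction}

\subsection{A Pontryagin--Thom theorem}
Fix a stack $\Yy$ and a group $G$, and abbreviate $y=y(\Yy,0)$. For a $G$-manifold $M$ and $G$-representations $V$ and $W$, we consider the following groupoids.
\begin{itemize}
\item $\Fl_n(M;V)$ consists of the flags of length $n$ from $(M\quot G,V)$ to $\Yy$, and $\Fl^1_n(M;V)$ of the single-valued ones.
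\item $A^W(M;V)$ consists of the single-valued correspondences together with a germ of an open embedding $\Mm\to(M\times W)\quot G$ over $M\quot G$. Equivalently, it is the part of $y((M\times W)\quot G;V\oplus W)$ where the support is proper over $M$.
\item $D^W_n(M;V)$ consists of the single-valued flags of length $n+1$ together with such an open embedding of the last term.
\end{itemize}
For $W\subseteq W\oplus U$, we define transition maps for $A^W$ and $D^W_n$ by replacing the open subset $O\subseteq M\times W$ and its vector field $s$ by $O\times U$ and $(x,u)\mapsto(s(x),u)$. The maps $g$ and $v$ are pulled back to $O\times U$. Let $W$ run through an exhaustive sequence starting at $0$. Forgetting the last term of a flag, or all the other terms, gives a zigzag
\begin{equation}\label{eq:zigzag}
\abs{\Fl_\bullet}\longleftarrow\abs{\Fl^1_\bullet}\longleftarrow\colim_W\abs{D^W_\bullet}\longrightarrow\colim_WA^W.
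\end{equation}
It is a zigzag of presheaves in $M$ under $y=A^0$. It is compatible with the structure maps of Construction~\ref{cons:underlying}, which only restrict to open subsets of $M$ and add a component to $v$.

\begin{proposition}\label{prop:zigzag}
For a closed $G$-manifold $M$, the maps \eqref{eq:zigzag} become equivalences after applying $L_\R$ and evaluating at $M$.
\end{proposition}
\begin{proof}
We regard all terms as presheaves $N\mapsto(-)(M\times N;V)$ on $\Mfld$ and show that the maps are shape equivalences.

\emph{The first map.} Let $\widetilde\Fl_n$ be the presheaf of flags with a chosen adapted selection. The map $\widetilde\Fl_n\to\Fl_n$ is fiberwise contractible, by convexity. The inclusion $\Fl^1_n\to\widetilde\Fl_n$ has a retraction, which replaces each $P_k$ by the chosen selection. This is a deformation retraction: at time $u$, use $P_k$ if $u\leq0$ and the chosen selection if $u>0$. This is a legitimate family, as convex vector fields need only admit a selection. So $\Fl^1_n\to\Fl_n$ is a shape equivalence.

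\emph{The third map.} The augmented simplicial object $D^W_\bullet\to A^W$ has an extra degeneracy, which repeats the last term. So $\abs{D^W_\bullet}\simeq A^W$.

\emph{The second map.} Let $\Emb^W_n$ be the presheaf of single-valued flags of length $n$ with a germ of an embedding $j$ of $\Mm_n$ into $(M\times N\times W)\quot G$ over $(M\times N)\quot G$. We treat the two maps in
\[
\colim_WD^W_n\longrightarrow\colim_W\Emb^W_n\longrightarrow\Fl_n^1
\]
separately.

A lift from $\Emb^W_n$ to $D_n^W$ is an extension of $(g,v,s)$ from $\Mm_n$ to a neighborhood of $Z$, such that $Ds-\mathrm{id}$ takes values in $T_{p_0}$ along $Z$. By the observation above, any such extension has zero locus $Z$ near $Z$. Let $r$ be the fiberwise nearest-point retraction onto $\Mm_n$. It is equivariant and defined near $Z$. One extension is
\[
\bigl(g\circ r,\ v\circ r,\ x\mapsto s(r(x))+x-r(x)\bigr);
\]
for this vector field, the derivative minus the identity is $(Ds-\mathrm{id})\circ Dr$. Any other extension $(g',v',s')$ deforms to this one: interpolate $v'$ and $s'$ linearly, and precompose $g'$ with the linear homotopy from the identity to $r$. This deformation is natural and constant on $\Mm_n$. So $D^W_n\to\Emb^W_n$ is fiberwise contractible.

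Now fix a single-valued flag over $M\times N$, and let $O\subseteq N$ be open and relatively compact. The part of $Z$ over $M\times\overline O$ is compact. By the Mostow--Palais theorem, an invariant neighborhood of it admits an equivariant embedding $j_0$ into some representation $W'$. Let $E^W$ be the pullback of $\Emb^W_n$ to $O$. The formula $((1-u)j,uj_0)$ defines a homotopy over $O$ from the transition map $E^W\to E^{W\oplus W'}$ to a map that factors through a section $O\to E^{W\oplus W'}$. Every $W$ in our sequence is followed by a term that contains a copy of $W\oplus W'$ extending $W$. Hence $\colim_WE^W\to O$ is a shape equivalence, and Lemma~\ref{lem:fiberwise}(1) applies.
\end{proof}

Let $\mathbb S^W$ be the pointed sheaf on $G$-manifolds of continuous equivariant maps to $S^W$ that are smooth on the preimage of $W$. As in Lemma~\ref{lem:J}, the maps $S^W\to\mathbb S^W\to T^W$ are inverted by $\Sh^G$. Restricting a section to the graph of a map to $S^W$ defines an evaluation map
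\[
\mathbb S^W\wedge A^W(-;V)\to y(-;V\oplus W).
\]
The resulting support is closed because the original one is proper over $M$.

\begin{proposition}\label{prop:support}
For every $G$-manifold $M$, evaluation induces an equivalence
\[
L_\R A^W(M;V)\iso\Hom_G\bigl(M,\Omega^Wy_G(V\oplus W)\bigr).
\]
\end{proposition}
\begin{proof}
The presheaf $F=y(-;V\oplus W)$ on $\SepStk_{/\BB G}$ is a sheaf. Indeed, closed subsets form a sheaf. For a fixed closed subset $C$ of a paracompact space, the germs along $C$ of sections of a sheaf are the sections of its restriction to $C$ \cite[Corollary~7.1.5.6]{HTT}, and these satisfy descent.

Put $\Ss=(M\times S^W)\quot G$. On $\SepStk_{/\Ss}$, let $F'\subseteq F$ be the subsheaf of sections whose support misses the preimage of $\infty$. Then $F'(\Ss\times N)=A^W(M\times N;V)$. Cover $\Ss$ by $\Ss_0=(M\times W)\quot G$ and $\Ss_\infty=(M\times(S^W\setminus0))\quot G$. By Theorem~\ref{thm:oka}, both $L_\R F'$ and $L_\R F$ are sheaves. They agree over $\Ss_0$, so
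\[
L_\R F'(\Ss)\simeq L_\R F(\Ss)\times_{L_\R F(\Ss_\infty)}L_\R F'(\Ss_\infty).
\]
Pulling back along the linear contraction of $S^W\setminus0$ onto $\infty$ preserves the support condition and ends at the zero morphism. So $L_\R F'(\Ss_\infty)\simeq*$. Hence $L_\R F'(\Ss)$ is the fiber of the restriction $L_\R F(\Ss)\to L_\R F(M\quot G)$ to $\infty$. Since $L_\R F$ is a homotopy invariant sheaf, \eqref{eq:Gspace} identifies this fiber as claimed.
\end{proof}

\begin{theorem}\label{thm:PT}
For every stack $\Yy$, the prespectrum $\widehat\Kk_\Yy$ is genuine, and $\iota$ induces an equivalence $\Sigma^\infty_+\Yy\simeq\widehat\Kk_\Yy$. Hence $\Sigma^\infty_+$ extends to a functor $\Corr\to\Gen$. If $\Xx=M\quot G$ with $M$ closed, this functor induces an equivalence
\[
\abs{\Corr(\Xx\times\Delta^\bullet,\Yy)}\iso\Hom_{\Gen}(\Sigma^\infty_+\Xx,\Sigma^\infty_+\Yy).
\]
\end{theorem}
\begin{proof}
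Apply Propositions~\ref{prop:zigzag} and~\ref{prop:support} to the orbits $M=G/K$. Together with \eqref{eq:susp}, they give
\begin{equation}\label{eq:Q}
(\Kk_\Yy)_G(V)\simeq\colim_W\Omega^W(S^{V\oplus W}\wedge Y_+).
\end{equation}
To identify the transition maps, let $(g,v,s)$ be an element of $A^W$. Its image in $A^{W\oplus U}$ evaluates at $(w,u)$ to $(g(w),v(w),s(w),u)$. This is the image of its value at $w$ under the structure map of $y$ for $u$. So the transition maps in \eqref{eq:Q} are the usual suspension maps. Evaluation also commutes with adding a component to $v$, so the structure maps in $V$ are the usual ones.

The right-hand side of \eqref{eq:Q} is thus the $\Omega$-$G$-spectrum associated with $\Sigma^\infty_+Y$, and $\iota$ is the inclusion of the term $W=0$. As this holds for all $G$, Proposition~\ref{prop:stable} shows that $\widehat\Kk_\Yy$ is genuine and that $\iota$ is a stable equivalence. The extension of $\Sigma^\infty_+$ is $\Yy\mapsto\widehat\Kk_\Yy$.

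By the Yoneda lemma, the map in the last statement is the canonical map
\[
L_\R\Kk_\Yy(\Xx;0)\to\widehat\Kk_\Yy(\Xx;0)\simeq\Hom_G(M,(\Kk_\Yy)_G(0)).
\]
The corresponding map for $A^W$ is an equivalence by Proposition~\ref{prop:support}. So is the one for $\colim_WA^W$, because $M$ is a compact object among $G$-spaces. Proposition~\ref{prop:zigzag} finishes the proof.
\end{proof}

\subsection{Sheaves with transfers}
\begin{definition}[Sheaf with transfers]
We let $\Shv^{\htp}(\Corr)$ and $\Shv^{\htp}(\Corr;\Sp)$ be the $\infty$-categories of presheaves of spaces, respectively spectra, on $\Corr$ whose restriction to $\SepStk$ is a homotopy invariant sheaf.
\end{definition}

Let $\Aa_0\subseteq\Corr$ be the full subcategory on the stacks $A\times\R^n$, where $A$ is a finite disjoint union of stacks $\BB G$, and put $\Aa=(\Aa_0)_\R$. Both $\Corr(-,\Yy)$ and $\Hom(\Sigma^\infty_+-,\Sigma^\infty_+\Yy)$ send finite disjoint unions to products. So by Theorem~\ref{thm:PT}, the functor $\Sigma^\infty_+$ identifies $\Aa$ with the full subcategory of $\Gen$ on the finite sums of objects $\Sigma^\infty_+\BB G$. In particular, $\Aa$ is additive. Let $\Fun^\times$ denote functors that preserve finite products. The next statement is a spectral Mackey functor theorem for compact Lie groups.

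\begin{proposition}\label{prop:mackey}
The restricted Yoneda functors are equivalences
\[
\Gen\simeq\Fun^\times(\Aa^{\op},\Sp)\qquad\text{and}\qquad\Gen_{\geq0}\simeq\Fun^\times(\Aa^{\op},\Spc).
\]
\end{proposition}
\begin{proof}
The objects of $\Aa$ are compact generators of $\Gen$, so the first functor preserves colimits. Since $\Aa$ is additive, $\Omega^\infty$ identifies the connective objects of $\Fun^\times(\Aa^{\op},\Sp)$ with $\Fun^\times(\Aa^{\op},\Spc)$ \cite[Proposition~C.1.5.7]{SAG}. Evaluation at $a\in\Aa$ is therefore corepresented by the connective object with zeroth space $\Hom(-,a)$. This object is $\map(-,a)$, because suspension spectra are connective. Thus the first functor sends a set of compact generators to a set of compact generators and induces equivalences on their mapping spectra. It is therefore an equivalence. Restricting to connective objects gives the second claim.
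\end{proof}

We can now complete the proof of the Main Theorem.

\begin{theorem}\label{thm:transfers}
The functors $E\mapsto\Hom(\Sigma^\infty_+-,E)$ and $E\mapsto\map(\Sigma^\infty_+-,E)$ define equivalences
\[
\Sp^{\gl}_{\geq0}\iso\Shv^{\htp}(\Corr)\qquad\text{and}\qquad\Sp^{\gl}\iso\Shv^{\htp}(\Corr;\Sp).
\]
\end{theorem}
\begin{proof}
We identify $\Sp^{\gl}$ with $\Gen$ by Theorem~\ref{thm:gen}. Restriction to $\Aa_0$ defines a functor
\[
r\colon\Shv^{\htp}(\Corr)\to\Fun^\times(\Aa^{\op},\Spc)\simeq\Gen_{\geq0},
\]
which is conservative by (a). For $E\in\Gen_{\geq0}$, the right Kan extension of $\Hom(\Sigma^\infty_+-,E)|_{\Aa_0}$ to $\Corr$ takes at a stack $\Yy$ the value
\begin{align*}
\Hom_{\PSh(\Aa)}\bigl(L_\R\Corr(-,\Yy),\Hom(-,E)\bigr)
&\simeq\Hom_{\PSh(\Aa)}\bigl(\Hom(-,\Sigma^\infty_+\Yy),\Hom(-,E)\bigr)\\
&\simeq\Hom_{\Gen}(\Sigma^\infty_+\Yy,E).
\end{align*}
The first equivalence is Theorem~\ref{thm:PT}. The second is Proposition~\ref{prop:mackey}, which applies because $\Sigma^\infty_+\Yy$ is connective.

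So the Kan extension is $\Hom(\Sigma^\infty_+-,E)$. Its restriction to $\SepStk$ is the homotopy invariant sheaf $E(-;0)$. Right Kan extension is therefore a fully faithful right adjoint of the conservative functor $r$, and hence an inverse to it. Passing to spectrum objects gives $\Shv^{\htp}(\Corr;\Sp)\simeq\Fun^\times(\Aa^{\op},\Sp)$, and the second claim follows from Proposition~\ref{prop:mackey}.
\end{proof}

\subsection{Restriction of isotropy groups}
Let $\Ff$ be a global family, that is, a nonempty class of compact Lie groups closed under isomorphisms, closed subgroups and quotients. Let $\Sp^{\gl}_\Ff$ be the localization of orthogonal spectra at the maps that induce equivalences of underlying $G$-spectra for all $G\in\Ff$. Let $\Thom_\Ff$ and $\Corr_\Ff$ be the full subcategories on the stacks with isotropy groups in $\Ff$, and define $\Gen_\Ff$ from $\Thom_\Ff$ as in Definition~\ref{def:gen}.

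\begin{corollary}\label{cor:families}
There are equivalences $\Gen_\Ff\simeq\Sp^{\gl}_\Ff\simeq\Shv^{\htp}(\Corr_\Ff;\Sp)$, and $\Shv^{\htp}(\Corr_\Ff)$ is equivalent to the $\infty$-category of connective objects of $\Sp^{\gl}_\Ff$.
\end{corollary}
\begin{proof}
Repeat Sections~\ref{sec:gen} and~\ref{sec:transfers} with all groups in $\Ff$. Every stack at which we evaluate a presheaf there is representable over a given stack, or is a finite disjoint union of such, so its isotropy groups again lie in $\Ff$. Statement (a) holds for stacks with isotropy in $\Ff$, by the same local argument; see also \cite[2.37]{CCL}. In Theorem~\ref{thm:gen} one uses the $\Ff$-level model structure of \cite[Proposition~4.3.5]{Sch18}, whose weak equivalences are detected by $X(V)^G$ for $G\in\Ff$ and faithful $V$.
\end{proof}

\end{document}
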